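\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\title[The topological B\"okstedt--Madsen map]{On the connectivity of the map from the topological cobordism category to $A$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}
\DeclareMathOperator{\hofib}{hofib}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Ebar}{\overline{\mathrm{Emb}}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
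\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hq}{/\!\!/}
\newcommand{\dotimes}{\otimes^{\mathbb{L}}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textup{(}\theenumi\textup{)}}

\begin{document}

\begin{abstract}
Raptis and Steimle lifted the B\"okstedt--Madsen map of the cobordism category of topological $d$-manifolds with boundary along the $A$-theory assembly map. They conjectured that the connectivity of the lift tends to infinity with $d$. We prove this conjecture. For odd $d\geq 9$ we show that the lift is $(d-3)$-connected, which is optimal up to an additive constant. For even $d$ we obtain a range of about $d/3$. The proof also gives, for $n\geq4$, a $(2n-3)$-connected map from the classifying space of smooth concordances of $D^{2n}$ to the looped Whitehead space of a point, with no restriction on the primes.
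\end{abstract}

\maketitle

\section{Introduction}

A bundle of compact manifolds has a parametrized Euler characteristic with values in Waldhausen's $A$-theory \cite{Wal85}. Dwyer, Weiss and Williams \cite{DWW} proved two index theorems for this invariant. If the bundle is smooth, the characteristic lifts along the unit map $Q(X_+)\to A(X)$. If the bundle is only topological, it lifts along the assembly map $\bA^{\%}(X)=X_+\wedge\bA(*)\to\bA(X)$.

Both theorems can be refined by means of cobordism categories. B\"okstedt and Madsen \cite{BM} constructed a map from the loop space of the smooth cobordism category to $A$-theory. Raptis and Steimle \cite{RS14} extended it to Genauer's category of manifolds with boundary \cite{Gen}, and proved that the extension \emph{is} the unit map. In \cite{RS20} they turned to the topological cobordism category of Gomez-Lopez and Kupers \cite{GLK}. For an $\RR^d$-bundle $\xi$ over $X$, let $\bC(\xi)$ be the spectrum associated with the looped classifying space of the cobordism category of topological $\xi$-manifolds with boundary. They found a natural factorization
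\[
\xymatrix{
\bC(\xi)\ar[rr]^{\tau^{\%}}\ar[drr]_{\tau} && \bA^{\%}(X)\ar[d]^{\text{assembly}}\\
&& \bA(X)
}
\]
of the B\"okstedt--Madsen map $\tau$. The exact analogue of the smooth theorem would say that $\tau^{\%}$ is an equivalence. This is false, and one is left with two questions:
\begin{enumerate}
\item[(1)] Does the connectivity of $\tau^{\%}$ tend to infinity with $d$?
\item[(2)] If it does, at what rate?
\end{enumerate}
It is conjectured in \cite{RS20} that the answer to (1) is yes.

We prove this conjecture, and we answer (2) up to an additive constant in odd dimensions. Theorem \ref{thm:main} states that, for every $\xi$, the map $\tau^{\%}$ is
\[
(d-3)\text{-connected for odd } d\geq 9,\qquad \lfloor (d+1)/3\rfloor\text{-connected for even } d\geq 10.
\]
Proposition \ref{prop:upper} shows that, for $X$ a point and $d$ large, it is not $(d+5)$-connected if $d$ is odd and not $(d-2)$-connected if $d$ is even. Our result for even $d$ therefore falls short of the bound $d-3$ that one would hope for. In that case, again for $X$ a point and $d$ large, we show that the map on homotopy groups is surjective with torsion kernel in degrees $\leq d-4$. We do not prove that this kernel vanishes.

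By Waldhausen's work \cite{Wal82,WJR} and Igusa's stability theorem \cite{Igu}, the source and the target of $\tau^{\%}$ over a point have abstractly isomorphic homotopy groups in degrees up to about $d/3$. To go further we need a new statement about the group $C(D^{2n})$ of smooth concordances of a disc. In Theorem \ref{thm:conc} we construct, for $n\geq 4$, a $(2n-3)$-connected map
\[
BC(D^{2n})\longrightarrow \Omega\Wh^{\Diff}(*).
\]
The range that follows from \cite{Igu,WJR} is about $2n/3$. The closest earlier result is due to Krannich \cite{Kra}, who relates $BC(D^{2n})$ to $\Omega K(\ZZ)$ by maps that are $p$-locally $\min(2n-4,2p-4-n)$-connected. A sequel that treats all primes is announced there; to our knowledge it has not appeared. Rationally, larger ranges are known by work of Krannich and Randal-Williams \cite{KRW}; see also \cite{GKK,LM} for other manifolds.

Our general strategy is Krannich's. We regard the disc as the first of the handlebodies $\natural^g(S^n\times D^{n+1})$, whose stable moduli space was determined by Botvinnik and Perlmutter \cite{BP}. As in \cite{KRW}, we compare their diffeomorphisms with self-embeddings. The new step is Theorem \ref{thm:homology}, which says that the stable integral homology of the framed self-embeddings is that of $B\GL_\infty(\Sph)$ in a range of about $2n$. It has two ingredients. The first is a vanishing theorem for homology with twisted coefficients, in the style of Betley \cite{Bet} and Scorichenko \cite{Sco}. The second is to raise the dimension of the handlebody, and then that of its spine, \emph{one step at a time}. The relevant homotopy groups are then tensor powers, rather than symmetric or exterior powers, and this is what makes the argument work at the prime $2$.

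\subsection*{Organization of the paper}
Section 2 collects the results on cobordism categories that we use. Section 3 contains the vanishing theorem and a lemma that propagates it along Postnikov towers. In section 4 we apply these to self-embeddings of handlebodies. The main results are proved in section 5. Section 6 comments on families and on even dimensions.

\section{The cobordism categories}

A map is \emph{homologically $c$-connected} if its relative integral homology vanishes in degrees $\leq c$. We write $\pi^s_j$ for the stable stems and $\Wh=\Wh^{\Diff}$. We shall use the natural splitting $A(X)\simeq Q(X_+)\times\Wh(X)$, in which the first factor is included by the unit map \cite{WJR}. We shall also use that the groups $\pi_jA(*)$ are finitely generated \cite{Dwy80}. A subscript $0$ on a loop space denotes its identity component.

\subsection{The smooth category}
Let $\cC_d^{\Diff}$ be the cobordism category of framed smooth manifolds with boundary. Its objects are compact $(d-1)$-manifolds. Its morphisms are compact $d$-dimensional cobordisms whose boundary consists of the two ends and a free part. The map $\tau\colon\Omega B\cC_d^{\Diff}\to A(*)$ comes from a simplicial map to the $S_\bullet$-construction. This sends a string of cobordisms $W_l\colon M_{l-1}\rightsquigarrow M_l$ to the filtered pointed space with subquotients $(W_{i+1}\cup\dots\cup W_j)/M_i$.

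\begin{thm}[Genauer \cite{Gen}, Raptis--Steimle {\cite[\S 6.1]{RS14}}]\label{thm:RS}
There is a weak equivalence $\Omega B\cC_d^{\Diff}\simeq QS^0$ under which $\tau$ is the unit map. In particular, the homotopy fiber of $\tau$ is $\Omega\Wh(*)$.
\end{thm}

\subsection{The topological category}
The definition of $\tau$ does not involve smooth structures. For a numerable $\RR^d$-bundle $\xi$ over $X$, it gives a map $\tau\colon\bC(\xi)\to\bA(X)$, where $\bC(\xi)$ is the spectrum denoted by $\Omega\mathbf{BCob}(\xi)$ in \cite{RS20}. By \cite[\S 3]{RS20}, the functor $\bC$ preserves homotopy colimits, and $\tau$ lifts to a natural transformation $\tau^{\%}\colon\bC(\xi)\to\bA^{\%}(X)$. For $X$ a point we write this map as
\[
\tau_d\colon\bC_d\longrightarrow\bA(*).
\]
The map of Theorem \ref{thm:RS} factors through $\Omega^\infty\tau_d$ by forgetting smooth structures. Taking products with an interval defines a map $\sigma\colon\bC_d\to\bC_{d+1}$ \cite[\S 3]{RS20}. The projections $W\times[0,1]\to W$ show that $\tau_{d+1}\sigma$ and $\tau_d$ agree on homotopy groups.

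Put $P_m=\Top(m+1)/\Top(m)$. This space contains $S^m=O(m+1)/O(m)$.

\begin{prop}\label{prop:groups}
For $d\geq 6$ we have $\bC_d\simeq\Sigma^{1-d}\Sigma^\infty P_{d-1}$. Moreover, $\pi_0\bC_d\cong\ZZ$, and
\[
\pi_j\bC_d\cong\pi_j^s\oplus\pi_{j-1}BC(D^{d-1})\qquad\text{for }1\leq j\leq d-1 .
\]
\end{prop}

\begin{proof}
Let $m=d-1$. By \cite[Theorem B and \S 7.4]{GLK}, the spectrum that models the looped category with boundary is an extension of the topological Madsen--Tillmann spectra of dimensions $d$ and $m$. For framings these are $\Sph^{-d}$ and $\Sigma^{-m}\Sigma^\infty_+P_m$. So it is the fiber of a map $\Sigma^{-m}\Sigma^\infty_+P_m\to\Sph^{-m}$. On $S^m\subset P_m$ this map restricts to its smooth counterpart, which collapses $S^m$ to a point. It is therefore split by the inclusion of the base point, and its fiber is $\Sigma^{-m}\Sigma^\infty P_m$.

By smoothing theory \cite[Essay V]{KS}, \cite{BL}, the pair $(P_m,S^m)$ is $(m+1)$-connected and $BC(D^m)\simeq\Omega^m\hofib(S^m\to P_m)$. Evaluation at the last basis vector gives a retraction $P_m\to\RR^{m+1}\setminus 0\simeq S^m$. Thus $\pi_j\bC_d\cong\pi_j^s\oplus\pi^s_{j+m}(P_m/S^m)$. For $j\leq m$, the Blakers--Massey and Freudenthal theorems identify the second summand with $\pi_{j+m}(P_m,S^m)$, which is $\pi_{j-1}BC(D^m)$ for $j\geq1$ and zero for $j=0$.
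\end{proof}

\subsection{Handlebodies}\label{sec:handle}
From here until the end of subsection \ref{sec:conc}, let $d=2n+1$ with $n\geq 4$. Let $V_g=\natural^g(S^n\times D^{n+1})\subset\RR^d$, and fix a $2n$-disc $D\subset\partial V_g$. Put
\[
\cM_g=\Fr(V_g)\hq\Diff_D(V_g),
\]
where framings and diffeomorphisms are standard near $D$. Since $\pi_nO(n+1)\to\pi_nO(d)$ is onto, any two framings are related by twisting the handles. So $\cM_g$ is connected. Note that $\cM_0\simeq BC(D^{2n})$.

The space $\cM=\coprod_g\cM_g$ is modelled by a monoid of endomorphisms of a disc in $\cC_d^{\Diff}$. These cobordisms contain a fixed strip in their free boundary, and $D$ is the union of the strip and the two ends. Throughout, the subscript $\infty$ denotes the homotopy colimit over $g$.

\begin{thm}[Botvinnik--Perlmutter {\cite[Theorems A* and E]{BP}}]\label{thm:BP}
The inclusion induces a weak equivalence $B\cM\to B\cC_d^{\Diff}$ and an integral homology isomorphism $\cM_\infty\to\Omega_0B\cC_d^{\Diff}$.
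\end{thm}

Let $\cM^{\Top}=\coprod_g\cM_g^{\Top}$ be the corresponding monoid in the topological category. By the Alexander trick, $\cM_0^{\Top}$ is contractible. Let $\cA^k_g$ be the classifying space of the pointed homotopy automorphisms of $\bigvee^gS^k$. Using suspension, define
\[
\cB_g=\hocolim_k\cA_g^k=B\GL_g(\Sph),\qquad\cB=\cB_\infty .
\]

\begin{lem}\label{lem:diagram}
There is a commutative diagram of pointed spaces, up to specified homotopies,
\[
\xymatrix@R=1.3pc{
\cM_0\ar[r]\ar[d] & \cM_\infty\ar[r]\ar[d] & \Omega_0B\cC_d^{\Diff}\ar[d]\\
\cM_0^{\Top}\ar[r]\ar[d] & \cM_\infty^{\Top}\ar[r]\ar[d] & \Omega^\infty_0\bC_d\ar[d]^{\tau_d}\\
{*}\ar[r] & \cA^n_\infty\ar[r] & \Omega_0^\infty\bA(*)
}
\]
in which the lower right horizontal map is the composite of $\cA^n_\infty\to\cB$ with a homology isomorphism.
\end{lem}

\begin{proof}
The rule $W\mapsto W/D$ is a map of monoids $\cM^{\Top}\to\coprod_g\cA^n_g$, where the target carries the wedge sum. In a composite $W_{i+1}\cup\dots\cup W_j$, the strip and the discs $M_i,\dots,M_j$ form a contractible subspace. Collapsing it gives a natural weak equivalence
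\[
(W_{i+1}\cup\dots\cup W_j)/M_i\longrightarrow\textstyle\bigvee_{i<l\leq j}W_l/D.
\]
So the simplicial map that defines $\tau$, restricted to the nerve of $\cM^{\Top}$, factors through the canonical map from the nerve of $\coprod_g\cA^n_g$ to the $S_\bullet$-construction. Passing to loop spaces and telescopes gives the diagram. The last assertion is Waldhausen's description of $A(*)$ as $\ZZ\times\cB^+$ \cite[Theorem 2.2.1]{Wal85}, together with the fact that suspension induces a self-equivalence of $A(*)$.
\end{proof}

\section{Stable homology with twisted coefficients}

Let $\Gamma=\pi_1\cB=\GL_\infty(\ZZ)$. Write $L_g=\ZZ^g$ and let $L_g^\vee$ be its dual. The colimits $L$ and $L^\vee$, formed by extending by zero, are $\Gamma$-modules. We put
\[
L^{a,b}=(L^\vee)^{\otimes a}\otimes L^{\otimes b}.
\]
In sections 3 and 4, the letter $A$ on its own denotes an abelian group with trivial action.

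\subsection{A vanishing theorem}
A functor $\Phi$ from finitely generated free abelian groups to abelian groups is \emph{polynomial} if one of its cross effects vanishes. Equivalently, there is an $r$ such that
\begin{equation}\label{eq:poly}
\sum_{S\subset\{1,\dots,r\}}(-1)^{|S|}\,\Phi\Bigl(f_0+\sum_{s\in S}f_s\Bigr)=0
\end{equation}
for all parallel homomorphisms $f_0,\dots,f_r$. We call a $\Gamma$-module \emph{pure} if it has the form $\Phi(L^\vee)=\colim_g\Phi(L_g^\vee)$, with $\Phi$ polynomial and $\Phi(0)=0$.

For discrete rings, results of the following kind go back to \cite{Bet,Sco}. The proof adapts the cross-effect argument that is used in that setting.

\begin{prop}\label{prop:vanish}
We have $H_*(\cB;M)=0$ if $M$ is pure, and also if $M=L^{a,b}\otimes A$ with $a\neq b$.
\end{prop}

\begin{proof}
Write $M=\colim M_g$, so that $H_*(\cB;M)=\colim H_*(\cB_g;M_g)$. Assume inductively that this colimit vanishes in degrees $<j$, and let $x\in H_j(\cB_g;M_g)$.

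Let $\mu\colon\cB_g\to\cB_{rg}$ be the map that tensors a free $\Sph$-module with $\Sph^{\oplus r}$. Each $\GL_g(\ZZ)$-equivariant homomorphism $\nu\colon M_g\to M_{rg}$ gives a class $(\mu,\nu)_*x$. The map $\mu$ extends over $\cB_g\times\cB_r$, so each $\gamma\in\pi_1\cB_r=\GL_r(\ZZ)$ defines a self-homotopy of $\mu$. Therefore
\begin{equation}\label{eq:invariance}
(\mu,(1\otimes\gamma)\nu)_*x=(\mu,\nu)_*x .
\end{equation}

Let $\iota\colon M_g\to M_{rg}$ be induced by the inclusion of the first summand. We claim that $(\mu,\iota)_*x$ and $x$ have the same image in $H_j(\cB;M)$. Indeed, $\mu$ factors as
\[
\cB_g\xrightarrow{\ \delta\ }\cB_g\times\cB_{(r-1)g}\xrightarrow{\ \oplus\ }\cB_{rg},
\]
where the first component of $\delta$ is the identity and the coefficients are taken from the first factor. The difference $\delta_*x-x\times[*]$ lies in the summand $H_j(\cB_g\times(\cB_{(r-1)g},*);M_g)$. By the K\"unneth theorem and the inductive hypothesis, it dies when we stabilize the first factor. Up to a permutation of coordinates this is the stabilization of the direct sum, and the claim follows.

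It remains to show that $(\mu,\iota)_*x=0$ for large $r$.

Suppose first that $M=\Phi(L^\vee)$. For $S\subset\{1,\dots,r\}$, let $\Delta_S\colon L_g^\vee\to L_g^\vee\otimes\ZZ^r$ be the map $v\mapsto v\otimes\sum_{s\in S}e_s$. We have $\Phi(\Delta_\varnothing)=0$, and all the other maps $\Phi(\Delta_S)$ lie in the $\GL_r(\ZZ)$-orbit of $\iota$. So \eqref{eq:poly} and \eqref{eq:invariance} give
\[
0=\sum_{S\neq\varnothing}(-1)^{|S|}(\mu,\iota)_*x=-(\mu,\iota)_*x.
\]

Suppose now that $M=L^{a,b}\otimes A$ with $a>b$; the case $a<b$ is dual. Tensoring with $w\in(L_r^\vee)^{\otimes a}\otimes L_r^{\otimes b}$ defines a map $\nu_w\colon M_g\to M_{rg}$, additively in $w$. The map $\iota$ corresponds to $w_0=(e_1^*)^{\otimes a}\otimes e_1^{\otimes b}$. By \eqref{eq:invariance}, it is enough to show that $w_0$ vanishes in the coinvariants of $\GL_r(\ZZ)$ for large $r$.

Let $w$ be any basis tensor in which $e_1$ occurs $c$ times and $e_1^*$ occurs more than $c$ times. We show by induction on $c$ that $w$ vanishes in the coinvariants for large $r$. Choose an index $s$ that does not occur in $w$, and let $w'$ be obtained from $w$ by replacing one factor $e_1^*$ with $e_s^*$. Let $\gamma$ be the elementary matrix with $\gamma e_1=e_1-e_s$. It sends $e_s^*$ to $e_s^*+e_1^*$ and fixes all other basis vectors and covectors. Thus $\gamma w'-w'$ is the sum of $w$ and of signed basis tensors in which $e_1$ occurs fewer than $c$ times and $e_1^*$ occurs at least $c$ times. There are no such terms if $c=0$, and otherwise they vanish by induction.
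\end{proof}

\subsection{Admissible modules}

\begin{lem}\label{lem:pure}
Submodules and quotients of pure modules are pure.
\end{lem}

\begin{proof}
Let $M\subset\Phi(L^\vee)$ be a submodule. It suffices to show that the groups $M\cap\Phi(L_g^\vee)$ form a subfunctor of $\Phi$. Given $f_0\colon L_g^\vee\to L_h^\vee$, let $f_1,\dots,f_r$ be the inclusions of $L^\vee_g$ as $r$ further disjoint blocks of coordinates in $L^\vee_{h+rg}$. For $S\neq\varnothing$, the map $f_0+\sum_{s\in S}f_s$ is split injective, so it is the restriction of an element of $\Gamma$. By \eqref{eq:poly}, $\Phi(f_0)$ is an integral combination of maps that preserve $M$.
\end{proof}

\begin{defn}
A $\Gamma$-module $M$ is \emph{admissible} if $H_*(\cB;M\otimes L^{a,0})=0$ for all $a\geq 0$.
\end{defn}

By Proposition \ref{prop:vanish}, pure modules and the modules $L^{2,1}\otimes A$ are admissible. If $M$ is admissible, then so is $M\otimes L^{a,0}$. If two terms of a short exact sequence are admissible, then so is the third.

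\subsection{Eilenberg--Mac Lane fibrations}

\begin{lem}\label{lem:EM}
Let $Y'\to Y$ be a fibration with fiber $K(\pi,i)$, where $i\geq 1$ and $\pi$ is abelian. Regard $\pi$ as a local system on $Y$, and let $N$ be another local system. Suppose that
\[
H_j(Y;N\dotimes\pi^{\dotimes r})=0\qquad\text{whenever } r\geq 1 \text{ and } j+ri<c .
\]
Then $H_j(Y,Y';N)=0$ for $j\leq c$.
\end{lem}

\begin{proof}
Call a parametrized chain complex $P$ over $Y$ \emph{good} if $H_j(Y;N\dotimes P)=0$ for $j<c$. Good complexes are closed under extensions, homotopy colimits, and tensor products with constant connective complexes. All $c$-connective complexes are good, and so are the complexes $(\Sigma^i\pi)^{\dotimes r}$ for $r\geq1$. Let $\bar C$ denote the fiber of the augmentation on integral chains, taken fiberwise over $Y$. We have to show that $\bar C(Y')$ is good.

Fibrations with fiber $K(\pi,i)$ are classified by $K(\pi,i+1)\hq\mathrm{Aut}(\pi)$. So $Y'$ is the homotopy equalizer of two sections of the bundle $K\to Y$ whose fibers are the simply connected spaces $K(\pi,i+1)$. We use three natural towers. In each of them the connectivity of the approximations tends to infinity.
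\begin{enumerate}
\item The Eilenberg--Moore tower of $\bar C(Y')$ has layers $(\Sigma^{-1}\bar C(K))^{\dotimes s}$, for $s\geq1$ \cite{Dwy74}.
\item The Goodwillie tower of $\Sigma^\infty\Omega^\infty$ \cite{AK} gives a tower for $\bar C(K)$ with layers $\bigl((H\ZZ\wedge\Sigma^{i+1}H\pi)^{\dotimes t}\bigr)_{h\Sigma_t}$, for $t\geq1$.
\item The Postnikov tower of the bimodule $H\ZZ\wedge H\ZZ$ gives a tower for $H\ZZ\wedge H\pi$ with layers $\Sigma^u\pi_u(H\ZZ\wedge H\ZZ)\dotimes\pi$, for $u\geq0$.
\end{enumerate}
Up to a $c$-connective term, $\bar C(Y')$ is therefore built, by extensions and homotopy orbits, from complexes $\Sigma^{r(i+1)-s}\pi^{\dotimes r}\dotimes P_0$ with $1\leq s\leq r$ and with $P_0$ constant and connective. These are good, because $r(i+1)-s\geq ri$.
\end{proof}

\section{Self-embeddings of handlebodies}

\subsection{A tower of moduli spaces}
For $e\geq d=2n+1$, let $V_g^e=V_g\times[-1,1]^{e-d}$. We denote the thickened disc in its boundary again by $D$. Let $\Emb(V^e_g)$ be the monoid of smooth self-embeddings that are homotopy equivalences and are the identity near $D$. They need not preserve the rest of the boundary. Define the connected space
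\[
\cE^e_g=\Fr(V^e_g)\hq\Emb(V^e_g).
\]
Thickening and suspension give a sequence of maps, compatible with increasing $g$,
\begin{equation}\label{eq:tower}
\cE^d_g\to\cE_g^{d+1}\to\dots\to\cA_g^n\to\cA_g^{n+1}\to\dots\to\cB_g .
\end{equation}
We identify $H_n(V^e_g)$ with $L_g$. We write $\Ebar(U,V)$ for the homotopy fiber, over the inclusion, of the map from embeddings to immersions relative to $D$. Finally, let $W_{g,1}$ be the closure of $\partial V_g\setminus D$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item Every component of $\Emb(V_g^e)$ contains a diffeomorphism, and there is a homotopy fiber sequence $BC(W_{g,1})\to\cM_g\to\cE_g^d$.
\item The map $\cE^e_g\to\cA^n_g$ is $(e-2n)$-connected. The loop space of its homotopy fiber is $\Ebar(V_g^e,V_g^e)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Shrink an embedding away from the free part of the boundary. Its complement is simply connected, by general position, and it is an $h$-cobordism. So it is a product, and the embedding is isotopic to a diffeomorphism. By isotopy extension, the fiber of $\Diff_D(V_g)\to\Emb(V_g)$ is the group of diffeomorphisms of a collar on $W_{g,1}$ that fix the inner end and the sides. This group is $C(W_{g,1})$. Adding framings does not change the fiber.

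(ii) By the Smale--Hirsch theorem, the construction of $\cE^e_g$ gives $\cA^n_g$ when embeddings are replaced with immersions. Since $V_g^e$ has an $n$-dimensional spine, the map from embeddings to immersions is $(e-2n-1)$-connected.
\end{proof}

\subsection{Suspending the spine}

\begin{prop}\label{prop:susp}
Let $k\geq n$. The homotopy fiber of $\cA^k_\infty\to\cA^{k+1}_\infty$ is connected. For $i\leq 2k-2$, its $i$-th homotopy group is the $\Gamma$-module $L^{1,2}\otimes\pi^s_{i-k}$.
\end{prop}

\begin{proof}
Both spaces have fundamental group $\Gamma$. Let $Z=\bigvee^gS^k$. For finite $g$, the group in question is
\[
\pi_i(\mathrm{map}_*(Z,\Omega\Sigma Z),\mathrm{map}_*(Z,Z))\cong L_g^\vee\otimes\pi_{i+k}(\Omega\Sigma Z,Z).
\]
The James construction gives $\pi_{i+k}(\Omega\Sigma Z,Z)\cong\pi_{i+k}(Z\wedge Z)\cong L_g^{\otimes2}\otimes\pi^s_{i-k}$ for $i+k\leq 3k-2$. These isomorphisms are compatible with conjugation and with increasing $g$.
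\end{proof}

\subsection{Thickening the handlebody}

\begin{prop}\label{prop:thick}
Let $e\geq 2n+1$, and let $G$ be the homotopy fiber of $\cE^e_\infty\to\cE^{e+1}_\infty$. Then $G$ is connected, and its homotopy groups, with the action of $\pi_1\cE^e_\infty$, are as follows.
\begin{enumerate}
\item For $1\leq i\leq n-2$, we have $\pi_iG\cong L^{2,0}\otimes\pi^s_{i+2n-e}$.
\item For $n-1\leq i\leq 2n-3$, the module $\pi_iG$ has a finite filtration whose quotients are admissible $\Gamma$-modules.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{lem:basic}(ii), the map $\pi_1\cE_\infty^e\to\Gamma$ is surjective and $\pi_1\cE_\infty^{e+1}=\Gamma$. So $G$ is connected.

\smallskip\noindent\emph{Step 1: embedding calculus.}
Fix $g$, and put $V=V_g^e$ and $V'=V_g^{e+1}$. For an open neighborhood $U$ of $D$ in $V$, let
\[
F(U)=\hofib\bigl(\Ebar(U,V)\to\Ebar(U,V')\bigr).
\]
The restriction $\Ebar(V',V')\to\Ebar(V,V')$ is an equivalence, by the uniqueness of tubular neighborhoods. So $F(V)$ is the loop space of the fiber of $\cE^e_g\to\cE^{e+1}_g$. By Lemma \ref{lem:basic}(i), the action of $\pi_1\cE^e_g$ is given by conjugation with diffeomorphisms of $V$. We may assume that these fix a given collar on $D$.

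We apply manifold calculus to $F$, in its version with boundary conditions \cite[Theorem 9.2 and \S 10]{Wei}, \cite[Corollary 2.5 and \S 5]{GW}. Our use of it to study group actions follows \cite{KuRW}. For embeddings of $V$ in an $e'$-manifold, the $r$-th Taylor approximation is $(1-n+r(e'-n-2))$-connected. Hence $F(V)\to T_3F(V)$ is $(2n-2)$-connected. As $T_1F$ is contractible, there is a fiber sequence
\begin{equation}\label{eq:layers}
\Lambda_3\longrightarrow T_3F(V)\longrightarrow\Lambda_2 ,
\end{equation}
where $\Lambda_r$ is the $r$-th layer.

The layer $\Lambda_r$ is a space of sections over the unordered configurations of $r$ points in $V$. The sections are required to be standard near the fat diagonal $\Delta$ and near the configurations that meet $D$. The fiber $K_r$ over a configuration $S$ is the homotopy fiber of the map between the total fibers of the two cubes $R\mapsto\Conf_R(V)$ and $R\mapsto\Conf_R(V')$, where $R\subset S$. Let $Z=V/D\simeq\bigvee^gS^n$. Ordered configuration spaces of $V$ are simply connected, so $\pi_qK_r$ is a $\Sigma_r$-module. The spectral sequence of a section space takes the form
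\begin{equation}\label{eq:federer}
E_2^{p,q}=\widetilde H^p_{\Sigma_r}(Z^{\wedge r}/\Delta;\pi_qK_r)\Longrightarrow\pi_{q-p}\Lambda_r .
\end{equation}
Here $\Sigma_r$ acts freely away from the base point, and $E_2^{p,q}=0$ for $p>rn$.

All of this is equivariant under diffeomorphisms. It is also compatible with increasing $g$. To see this, form $V_{g+1}^e$ by gluing along a part of $D$, and work with open sets that contain the separating disc. Extension by the identity is then a natural transformation $F_g(U\cap V_g^e)\to F_{g+1}(U)$. On \eqref{eq:federer} it acts on the base through the collapse map $\bigvee^{g+1}S^n\to\bigvee^gS^n$, and on the coefficients through the inclusion $V^e_g\subset V^e_{g+1}$. We may therefore pass to the colimit over $g$, and we do so when we describe modules below.

\smallskip\noindent\emph{Step 2: the third layer.}
Take homotopy fibers in the direction of one of the three points. This identifies the total fiber of the cube $\Conf_R(V)$ with that of the square formed by $V\vee S^{e-1}\vee S^{e-1}$ and its retracts. By the Hilton--Milnor theorem, its homotopy groups are sums of homotopy groups of spheres, indexed by the basic words that involve both copies of $S^{e-1}$. These spheres have dimension at least $2e-3$. They have dimension at least $2e+n-4$ if the word also involves a sphere of $V$.

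The same holds for $V'$, with $e+1$ in place of $e$. So $K_3$ is $(2e-4)$-connected. Moreover, for $q\leq 2e+n-6$, the inclusion of the collar on $D$ induces an isomorphism on $\pi_qK_3$. In this range, which includes all $q\leq 5n-4$, the module $\pi_qK_3$ is independent of $g$ and the diffeomorphisms act trivially on it.

For a fixed $\Sigma_3$-module $N$, the group $\widetilde H^p_{\Sigma_3}(Z^{\wedge3}/\Delta;N)$ is a contravariant homotopy functor of the wedge of $n$-spheres $Z$. Hence it is a covariant functor of $H^n(Z)=L_g^\vee$. It vanishes for $g=0$. Its fourth cross effect vanishes too, because three points lie in at most three wedge summands. By \eqref{eq:federer} and Lemma \ref{lem:pure}, we conclude:
\begin{equation}\label{eq:layer3}
\begin{gathered}
\pi_j\Lambda_3=0\ \text{ for } j\leq n-2,\\
\pi_j\Lambda_3 \text{ has a finite filtration with pure quotients for } j\leq 2n-4 .
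\end{gathered}
\end{equation}

\smallskip\noindent\emph{Step 3: the second layer.}
We have $\pi_qK_2=\pi_{q+1}(\Conf_2(V'),\Conf_2(V))$. Let $t_1$ and $t_2$ be the last coordinates of the two points. Then $\Conf_2(V')$ is the union of the halves $t_1\geq t_2$ and $t_1\leq t_2$. Each half is equivalent to $V^2$, their intersection is equivalent to $\Conf_2(V)$, and $\Sigma_2$ interchanges them. The pair $(V^2,\Conf_2(V))$ is $(e-1)$-connected. So, for $q+1\leq 2e-3$, homotopy excision shows that $\pi_qK_2$ is \emph{induced} from
\[
N_q=\pi_{q+1}(V^2,\Conf_2(V))\cong\pi_{q+1}(V,V\setminus\mathrm{pt})\cong\pi_q(\Omega V_+\wedge S^{e-1}).
\]
For the last isomorphism we put the point in the collar. Then $V\setminus\mathrm{pt}\simeq V\vee S^{e-1}$, equivariantly under the diffeomorphisms.

For $q\leq 4n-3$ the group $N_q$ is stable. Since $\Sigma\Omega V\to V$ is $(2n-1)$-connected, we obtain
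\[
N_q\cong\pi^s_{q-e+1}\oplus(L_g\otimes\pi^s_{q-e-n+2}).
\]
By Shapiro's lemma, $E_2^{p,q}=\widetilde H^p(Z\wedge Z/\Delta;N_q)$. This is concentrated in the columns $p=2n$ and $p=n+1$. In total degrees $q-p\leq 2n-3$ we find
\begin{align*}
E_2^{2n,q}&=(L^{2,0}\otimes\pi^s_{q-e+1})\oplus(L^{2,1}\otimes\pi^s_{q-e-n+2}),\\
E_2^{n+1,q}&=L^{1,0}\otimes\pi^s_{q-e+1}.
\end{align*}
There is no second summand in the last line, because there $q\leq 3n-2<e+n-2$. The terms $L^{2,1}\otimes\pi^s_*$ and $L^{1,0}\otimes\pi^s_*$ occur only in total degrees $\geq n-1$.

\smallskip\noindent\emph{Step 4: conclusion.}
Let $j=i-1\leq 2n-4$, so that $\pi_iG=\pi_jT_3F(V)$.

If $j\leq n-3$, then \eqref{eq:layer3} and Step 3 show that this group is $E_2^{2n,2n+j}=L^{2,0}\otimes\pi^s_{i+2n-e}$. For $j=0$ we must check that the group structures agree. The bijection is given by the primary difference class $\delta(u,1)$ between the section of $u\in F(V)$ and the standard section. Difference classes are additive and natural under precomposition, and each $v\in F(V)$ acts trivially on the homology of $V$. Thus
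\[
\delta(uv,1)=\delta(uv,v)+\delta(v,1)=\delta(u,1)+\delta(v,1).
\]
This proves (i).

In general, $\pi_j\Lambda_2$ is an extension of a submodule of $E_2^{n+1,n+1+j}$ by the quotient of $E_2^{2n,2n+j}$ by the image of $E_2^{n+1,n+2+j}$. The first of these two pieces is pure, and the second is admissible. By \eqref{eq:layers}, $\pi_jT_3F(V)$ is an extension of the kernel of $\pi_j\Lambda_2\to\pi_{j-1}\Lambda_3$ by a quotient of $\pi_j\Lambda_3$. This quotient is filtered by pure modules, by \eqref{eq:layer3} and Lemma \ref{lem:pure}. Passing to the kernel replaces each of the two pieces of $\pi_j\Lambda_2$ with a submodule whose cokernel is a subquotient of $\pi_{j-1}\Lambda_3$. Such a cokernel is filtered by pure modules, so the submodule is again admissible. This proves (ii).
\end{proof}

\subsection{The stable homology of self-embeddings}

\begin{thm}\label{thm:homology}
The map $\cE^d_\infty\to\cB$ is homologically $(2n-2)$-connected.
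\end{thm}

\begin{proof}
For large $e$ and $k$, the maps $\cE^e_\infty\to\cA^n_\infty$ and $\cA^k_\infty\to\cB$ are $(2n-2)$-connected. Refine the finitely many remaining maps in \eqref{eq:tower} by their Moore--Postnikov towers, and refine these further by the filtrations of Proposition \ref{prop:thick}(ii). This factors $\cE^d_\infty\to\cB$ into finitely many maps $Y'\to Y$. Each of them is either $(2n-2)$-connected, or is a fibration with fiber $K(\pi,i)$ of one of three types:
\begin{itemize}
\item[(I)] $\pi=L^{1,2}\otimes A$ and $i\geq n$;
\item[(II)] $\pi=L^{2,0}\otimes A$ and $i\geq1$;
\item[(III)] $\pi$ is admissible and $i\geq n-1$.
\end{itemize}
Type (I) occurs only between $\cA^n_\infty$ and $\cB$, and the other two types do not occur there. Starting from $\cB$, we prove the following two statements for every space $Y$ in this factorization:
\begin{itemize}
\item[(a)] $H_j(\cB,Y;L^{a,0})=0$ for $j\leq 2n-2$ and all even $a\geq0$;
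\item[(b)] $H_j(Y;M)=0$ for $j\leq n-2$ and all admissible $M$.
\end{itemize}
Both hold for $\cB$, and both are preserved by $(2n-2)$-connected maps. Statement (b) is preserved by all $(n-1)$-connected maps, and so by types (I) and (III). To see that (a) is preserved, we apply Lemma \ref{lem:EM} with $N=L^{a,0}$ and $c=2n-2$. In types (I) and (III) only the case $r=1$ has to be checked, since $2i\geq c$.

\emph{Type} (I). The map $Y\to\cB$ is $n$-connected. So for $j\leq n-1$ we have
\[
H_j(Y;L^{a,0}\otimes\pi)\cong H_j(\cB;L^{a+1,2}\otimes A).
\]
This group vanishes by Proposition \ref{prop:vanish}, because $a+1$ is odd.

\emph{Type} (II). By (a) and Proposition \ref{prop:vanish}, we have $H_j(Y;L^{a+2r,0})=0$ for $j\leq 2n-3$ and $r\geq1$. The same is then true with coefficients in
\[
L^{a+2r,0}\otimes A^{\dotimes r}=N\dotimes\pi^{\dotimes r},
\]
which gives (a) for $Y'$. For (b), note that $M\otimes L^{2r,0}$ is admissible. So Lemma \ref{lem:EM} applies in the same way with $N=M$ and $c=n-1$.

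\emph{Type} (III). The module $L^{a,0}\otimes\pi$ is admissible. By (b), its homology over $Y$ vanishes in degrees $\leq n-2$, and $c-i\leq n-1$.

The theorem is statement (a) for $Y=\cE^d_\infty$ and $a=0$.
\end{proof}

\section{The B\"okstedt--Madsen map to $A$-theory}

\subsection{Comparison with the concordance space}\label{sec:conc}
We need the following sharp form of a consequence of Morlet's disjunction lemma.

\begin{lem}\label{lem:morlet}
The map $BC(D^{2n})\to BC(W_{g,1})$ is $(2n-3)$-connected.
\end{lem}

\begin{proof}
Put $W=W_{g,1}$, and let $P\subset W$ be the union of the cocores of its $n$-handles. Restriction gives a fiber sequence $C(D^{2n})\to C(W)\to CE(P,W)$, whose base is the space of concordance embeddings. We must show that this base is $(2n-4)$-connected.

For a submanifold of handle dimension $p\leq m-3$ in an $m$-manifold, the stabilization map on concordance embeddings is $(2m-p-5)$-connected \cite[Theorem A]{GKK}. So the map from $CE(P,W)$ to its stable version is $(3n-5)$-connected. The stable parametrized $h$-cobordism theorem \cite{WJR} now gives
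\[
\pi_jCE(P,W)\cong\pi_{j+2}(\Wh(W),\Wh(*))\qquad\text{for } j\leq 2n-4.
\]

We have $W\simeq\Sigma Z'$, where $Z'$ is a wedge of $(n-1)$-spheres. By \cite{CCGH,BCCGHM},
\[
\Omega\widetilde A(\Sigma Z')\simeq\prod_{r\geq1}Q\bigl((Z'^{\wedge r})_{hC_r}\bigr).
\]
Hence, for $i\leq 2n-2$, the group $\pi_i\widetilde A(W)$ is isomorphic to the finitely generated group $\widetilde\pi^s_i(W)$. It is also the direct sum of $\widetilde\pi^s_i(W)$ and $\pi_i(\Wh(W),\Wh(*))$. So the second summand is zero.
\end{proof}

Let $\Theta$ be the homotopy fiber of $\tau\colon\Omega_0B\cC_d^{\Diff}\to\Omega^\infty_0\bA(*)$. By Theorem \ref{thm:RS}, $\Theta\simeq\Omega\Wh(*)$. This space is connected, because $\pi_1^s\to\pi_1A(*)=K_1(\ZZ)$ is an isomorphism. The outer square in Lemma \ref{lem:diagram} defines a map
\[
\kappa\colon BC(D^{2n})\simeq\cM_0\longrightarrow\Theta .
\]

\begin{thm}\label{thm:conc}
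For $n\geq4$, the map $\kappa\colon BC(D^{2n})\to\Omega\Wh^{\Diff}(*)$ is $(2n-3)$-connected.
\end{thm}

\begin{proof}
Put $\Theta'=\hocolim_gBC(W_{g,1})$. Lemmas \ref{lem:diagram} and \ref{lem:basic} give a map of homotopy fiber sequences
\[
\xymatrix@R=1.3pc{
\Theta'\ar[r]\ar[d] & \cM_\infty\ar[r]\ar[d] & \cE^d_\infty\ar[d]\\
\Theta\ar[r] & \Omega_0B\cC_d^{\Diff}\ar[r] & \Omega^\infty_0\bA(*).
}
\]
Since $\cE_0^d$ is contractible, $\kappa$ is the composite $BC(D^{2n})\to\Theta'\to\Theta$. The middle vertical map is a homology isomorphism by Theorem \ref{thm:BP}. The right-hand one is homologically $(2n-2)$-connected by Theorem \ref{thm:homology} and Lemma \ref{lem:diagram}.

The lower fibration is principal and has connected fiber, so its monodromy on $H_*(\Theta)$ is trivial. In the upper fibration, the monodromy is given by conjugation with diffeomorphisms of $V_g$. These can be chosen to be the identity on a neighborhood of $D$ that contains the support of $C(D^{2n})$. By Lemma \ref{lem:morlet}, the monodromy on $H_j(\Theta')$ is therefore trivial for $j\leq 2n-3$.

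Let $Y\to\cE^d_\infty$ be the pullback of the lower fibration. By the Serre spectral sequence, $Y\to\Omega_0B\cC_d^{\Diff}$ is homologically $(2n-2)$-connected. It follows that $\cM_\infty\to Y$ is homologically $(2n-3)$-connected.

Suppose that the first non-zero group $H_q(\Theta,\Theta')$ lies in a degree $q\leq 2n-3$. Its module of coinvariants under $\pi_1\cE^d_\infty$ is $H_q(Y,\cM_\infty)$, which is zero. On the other hand, it is an extension of a submodule of $H_{q-1}(\Theta')$ by a quotient of $H_q(\Theta)$, and both of these modules are trivial. A non-zero extension of trivial modules has non-zero coinvariants. This contradiction shows that $\Theta'\to\Theta$ is homologically $(2n-3)$-connected. By Lemma \ref{lem:morlet}, so is $\kappa$.

Finally, $BC(D^{2n})$ is simply connected by Cerf's theorem \cite{Cerf}. So $H_1(\Theta)=0$, and the loop space $\Theta$ is simply connected as well. The Whitehead theorem completes the proof.
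\end{proof}

\subsection{Comparison with the assembly map}

\begin{thm}\label{thm:main}
Let $\xi$ be a numerable $\RR^d$-bundle over a space $X$, and consider the map $\tau^{\%}\colon\bC(\xi)\to\bA^{\%}(X)$.
\begin{enumerate}
\item If $d\geq9$ is odd, then $\tau^{\%}$ is $(d-3)$-connected.
\item If $d\geq10$ is even, then $\tau^{\%}$ is $\lfloor(d+1)/3\rfloor$-connected. If in addition $X$ is a point, then it is surjective on $\pi_j$ for $j\leq d-4$.
\end{enumerate}
In particular, the connectivity of $\tau^{\%}$ tends to infinity with $d$, uniformly in $\xi$.
\end{thm}

\begin{proof}
The source and the target both preserve homotopy colimits. So $\tau^{\%}$ is a homotopy colimit, indexed by $X$, of maps equivalent to $\tau_d$. It is therefore enough to consider $\tau_d$. On $\pi_0$ this map is an isomorphism, since $\pi_0\bC_d\cong\ZZ$ and a disc maps to a generator of $\pi_0A(*)=\ZZ$.

(i) Let $d=2n+1$. Let $\Theta^{\Top}$ be the homotopy fiber of $\Omega_0B\cC_d^{\Diff}\to\Omega_0^\infty\bC_d$. The space $\cM_0^{\Top}$ is contractible, so Lemma \ref{lem:diagram} shows that $\kappa$ factors through the map $\Theta^{\Top}\to\Theta$. By Theorem \ref{thm:conc}, this map is surjective on $\pi_{j-1}$ for $j\leq 2n-2$. Consider the diagram with exact rows
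\[
\xymatrix@R=1.3pc{
\pi_j^s\ar[r]\ar@{=}[d] & \pi_j\bC_d\ar[r]\ar[d]^{\tau_d} & \pi_{j-1}\Theta^{\Top}\ar[r]\ar@{->>}[d] & \pi^s_{j-1}\ar@{=}[d]\\
\pi_j^s\ar[r] & \pi_jA(*)\ar[r] & \pi_{j-1}\Theta\ar[r] & \pi_{j-1}^s .
}
\]
By the four lemma, $\tau_d$ is surjective on $\pi_j$ for $1\leq j\leq 2n-2$.

For $1\leq j\leq 2n-3$, Proposition \ref{prop:groups} and Theorem \ref{thm:conc} give abstract isomorphisms
\[
\pi_j\bC_d\cong\pi_j^s\oplus\pi_{j-1}BC(D^{2n})\cong\pi_j^s\oplus\pi_j\Wh(*)\cong\pi_jA(*).
\]
A surjection between isomorphic finitely generated abelian groups is a bijection. So $\tau_d$ is $(2n-2)$-connected, and $2n-2=d-3$.

(ii) On homotopy groups, $\tau_{d-1}$ factors through $\tau_d$. So (i) shows that $\tau_d$ is surjective in degrees $j\leq d-4$. Applying (i) to $\tau_{d+1}$ and using Proposition \ref{prop:groups}, we find that for $1\leq j\leq d-4$
\begin{equation}\label{eq:even}
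\pi_j\bC_d\cong\pi_j^s\oplus\pi_{j-2}C(D^{d-1}),\qquad\pi_jA(*)\cong\pi_j^s\oplus\pi_{j-2}C(D^{d}),
\end{equation}
where $\pi_{-1}$ is read as zero.

By Igusa's theorem \cite{Igu}, the stabilization map $C(D^m)\to C(D^{m+1})$ is $\phi$-connected if $m\geq\max(2\phi+7,3\phi+4)$. For $m=d-1$ with $d\geq10$ even, we may take $\phi=\lfloor(d-5)/3\rfloor$. The two groups in \eqref{eq:even} are then isomorphic for $j\leq\phi+1$, so $\tau_d$ is bijective in these degrees. Thus $\tau_d$ is $(\phi+2)$-connected, and $\phi+2=\lfloor(d+1)/3\rfloor$.
\end{proof}

Combining part (i) with Proposition \ref{prop:groups} and the Freudenthal theorem, we obtain the following statement about homeomorphisms of Euclidean spaces.

\begin{cor}
For $n\geq4$, the map $\tau_{2n+1}$ induces a $(4n-2)$-connected map
\[
\Top(2n+1)/\Top(2n)\longrightarrow\Omega^\infty\Sigma^{2n}\bA(*).
\]
\end{cor}

\subsection{Upper bounds}

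\begin{prop}\label{prop:upper}
\begin{enumerate}
\item If $d\geq14$ is even, then $\tau_d$ is a rational isomorphism on $\pi_j$ for $j\leq d-4$, and it is not rationally injective on $\pi_{d-3}$.
\item If $d\geq25$ is odd, then $\tau_d$ is not rationally injective on $\pi_{d+4}$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\QQ[i]$ for a copy of $\QQ$ in degree $i$. By Borel's computation, $\pi_*A(*)\otimes\QQ=\QQ[0]\oplus\bigoplus_{s\geq1}\QQ[4s+1]$. By \cite[Theorem C]{KRW}, for $n\geq3$ and in degrees $\leq 5n-6$, we have
\begin{align*}
\pi_*(\Top/\Top(2n))\otimes\QQ&=\QQ[2n],\\
\pi_*(\Top/\Top(2n+1))\otimes\QQ&=\QQ[4n]\oplus\textstyle\bigoplus_{s\geq1}\QQ[2n+4s+2].
\end{align*}
The space $P_m$ is the homotopy fiber of $\Top/\Top(m)\to\Top/\Top(m+1)$.

(i) Let $d=2n+2$, with $n\geq6$. In degrees $\leq 4n$ the long exact sequence gives
\[
\pi_*P_{2n+1}\otimes\QQ=\QQ[2n+1]\oplus\QQ[4n]\oplus\textstyle\bigoplus_{s\geq1}\QQ[2n+4s+2].
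\]
These degrees lie in the stable range for $P_{2n+1}$. By Proposition \ref{prop:groups}, the groups $\pi_j\bC_d$ and $\pi_jA(*)$ have the same rank for $j\leq 2n-2$. For $j=2n-1$ the rank of the first is larger by one. The claim now follows from the surjectivity in Theorem \ref{thm:main}(ii).

(ii) Let $d=2n+1$, with $n\geq12$. In degrees $\leq 4n+5$, the minimal model of $P_{2n}$ has a generator $x$ of degree $2n$, a generator of degree $4n-1$, and generators $y_s$ of degree $2n+4s+1$ for $s\geq1$. It has no non-zero elements of degree $4n+4$, and no non-zero decomposable elements of degree $4n+6$. Hence $H^{4n+5}(P_{2n};\QQ)$ has a basis consisting of $xy_1$ and the generator $y_s$ of that degree, if there is one. So the rank of $\pi_{2n+5}\bC_d$ exceeds that of $\pi_{2n+5}A(*)$ by one.
\end{proof}

\section{Concluding remarks}

\subsection{Families}
The lift $\tau^{\%}$ is defined in \cite{RS20}, more generally, for a family of $\RR^d$-bundles parametrized by a space $B$. It is then the map that the fiberwise $\tau^{\%}$ induces on spectra of sections over $B$. If $B$ is a CW complex of dimension $b$, obstruction theory shows that the connectivity statements of Theorem \ref{thm:main} hold for this map, with the bounds lowered by $b$.

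\subsection{Even dimensions}
Proposition \ref{prop:upper} shows that $d-3$ is the largest bound that could hold for all large $d$. We have proved it only for odd $d$. For even $d$ and $1\leq j\leq d-4$, the isomorphisms \eqref{eq:even} locate the difficulty exactly: $\tau_d$ is bijective on $\pi_j$ if and only if $\pi_{j-2}C(D^{d-1})$ and $\pi_{j-2}C(D^d)$ are isomorphic. What remains is thus the integral stability problem for concordances of odd-dimensional discs.

The proof of Theorem \ref{thm:homology} applies to $\cE^e_\infty$ for every $e\geq 2n+1$, and in particular for $e=2n+2$. The input that we lack in that dimension is an analogue of Theorem \ref{thm:BP} for the handlebodies $\natural^g(S^n\times D^{n+2})$.

\end{document}
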